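# Bimodule growth, infinite multiplicity and 1-bounded entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that, in an algebra of positive 1-bounded entropy, the bimodule generated over two amenable subalgebras by the words of length $n$ in a generating set has dimension exponential in $n$. As a consequence, no nonamenable subfactor of a free group factor is weakly thin or has an abelian subalgebra of finite multiplicity. Moreover, the Pukánszky invariants of masas in a free group factor are precisely the sets containing $\infty$.

## Introduction.

Building on work of Voiculescu [17] and Ge [7], Dykema [5] proved that the free group factors $L(F_r)$ do not have Popa's property C, and that $L^2(L(F_r))$ is not finitely generated as a bimodule over any abelian subalgebra. Ge and Popa [8] treated pairs of hyperfinite subalgebras, showing that $m$ vectors do not suffice when $r>2m+2$. A factor for which finitely many vectors suffice over some such pair is called *weakly thin*. For two hyperfinite subfactors of $L(F_r)$, infinite multiplicity of the coarse bimodule is stated in [16, 2.9]; it also follows from [8] and the recently announced isomorphism of the free group factors [14]. These arguments need generators of large free entropy dimension.

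Hayes [9] replaced free entropy dimension by the 1-bounded entropy $h$, which originates in work of Jung [13]. He proved that $h(M)>0$ excludes property C, and that it forces $L^2(M)$ to have a *nonzero* coarse part over every diffuse amenable subalgebra. By the solution of the Peterson–Thom conjecture [10], [2], [3], every nonamenable subalgebra of $L(F_r)$ has positive entropy. It was deduced in [11] that the orthocomplement of a maximal amenable subalgebra of $L(F_r)$ *embeds* in a multiple of the coarse bimodule.

We show that positive entropy alone makes the coarse part as large as it can be. Suppose $N\subseteq M$ is generated by finitely many unitaries and $h(N:M)>0$. Theorem 3.2 gives $c>0$ such that, for all large $n$ and all amenable $P,Q\subseteq M$,
$$\dim\ \overline{\operatorname{span}}\,\bigl(P\cdot\{\text{words of length}\le n\}\cdot Q\bigr)\ \ge\ e^{cn},$$
where $\dim$ is the von Neumann dimension of the coarse part. The same holds for any bimodule that contains the words to within $c$. Since there are only exponentially many words, the order of growth is best possible. This contains both theorems of [5], and shows that a weakly thin factor has $h\le0$.

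Theorem 4.1 says that a separable II$_1$-factor with $h>0$ contains infinitely many copies of the whole coarse bimodule over any two diffuse amenable subalgebras. For masas in $L(F_r)$, the multiplicity function was known to be unbounded (see [11]), and all sets containing $\infty$ were known to be Pukánszky invariants [6]. We conclude that no other sets occur, and that the embedding of [11] can be taken to be an isomorphism. We do not use [14]. Like all results based on microstates, ours say nothing about algebras that do not embed in $R^\omega$.

The step from a small bimodule to a small space of matrices is that of [17], [7], [5] and [9]. In place of the volume estimate that follows it there, we count almost orthogonal vectors, as in coding theory. For the counting of irreducible representations by separated vectors see Pisier [15], and for the link between positive entropy and irreducibility see Jekel [12]. The difficulty is that microstates need not have a spectral gap, and §2 is devoted to it.

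## §1. Conventions and two elementary lemmas.

Throughout, $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and subalgebras are unital von Neumann subalgebras.

*Norms.* The normalized trace on $M_k=M_k(\mathbf C)$ is $\operatorname{tr}$. For a finite family $\xi=(\xi_i)_{i\in I}$ in $M_k$ or $L^2(M)$ we put $\|\xi\|_2^2=|I|^{-1}\sum\|\xi_i\|_2^2$ and use the corresponding inner product. Operators act on families entrywise, and $\Pi_V$ is the orthogonal projection onto $V$. For families in $M_k$, let
$$d(X,Y)=\min_{v\in U(k)}\|X-vYv^*\|_2 .$$
We write $\operatorname{cov}_\varepsilon(\Omega)$ for the least number of sets of $d$-diameter $\le\varepsilon$ that cover $\Omega$.

*Words.* Fix $s\in\mathbf N$. Let $S$ be a list of $4s$ letters: $s$ generators, their inverses, and $2s$ copies of the identity. For an $s$-tuple $\sigma$ of unitaries and $w\in S^n$, let $\sigma(w)$ be the corresponding product, and put $\sigma^{(n)}=(\sigma(w))_{w\in S^n}$. Uniform averages are written $\mathbf E$. For two such tuples, put
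$$T_{\sigma,\sigma'}\xi=\mathbf E_{g\in S}\,\sigma(g)\xi\sigma'(g)^*,\qquad
\mathcal E_{\sigma,\sigma'}(\xi)=\langle(1-T_{\sigma,\sigma'})\xi,\xi\rangle=\tfrac14\|\sigma\xi-\xi\sigma'\|_2^2 .$$
Then $0\le T_{\sigma,\sigma'}\le1$ on $L^2$. If $\sigma'=\sigma$ we write $T_\sigma$ and $\mathcal E_\sigma$.

*Microstates.* Let $\mathcal O$ consist of a finite set $X\subset M$, a degree and a tolerance. Then $\Gamma_k(\mathcal O)$ is the set of maps $\pi:X\to M_k$ with $\|\pi(x)\|\le\|x\|$ that preserve $*$-moments up to that degree, within that tolerance. We also require $\pi$ to preserve self-adjointness and unitarity; by functional calculus this does not affect the entropy. A statement holds for *accurate* microstates if, for some $\mathcal O$, it holds on $\Gamma_k(\mathcal O)$ for all $k$. For a finite tuple $x$, put
$$h_\varepsilon(x:M)=\inf_{\mathcal O}\limsup_{k\to\infty}k^{-2}\log\operatorname{cov}_\varepsilon\{\pi(x)\mid\pi\in\Gamma_k(\mathcal O)\}.$$
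Then $h(N:M)$ is the supremum over $\varepsilon>0$ and finite tuples $x$ in $N$, and $h(M)=h(M:M)$. If $x$ generates $N$, that one tuple suffices. See [9, Appendix A] and [11, Appendix A].

*Coarse dimension.* Let $P,Q\subseteq M$, let $\mathcal A=P\odot Q^{op}$ be the algebraic tensor product, and let $\bar{\mathcal A}=P\bar\otimes Q^{op}$. The *coarse part* $K_c$ of a Hilbert $P$–$Q$ bimodule $K$ consists of the vectors whose vector functionals on $\mathcal A$ extend normally to $\bar{\mathcal A}$. It is the largest subbimodule that embeds in a multiple of $L^2(P)\otimes L^2(Q)$, and its projection commutes with all bimodule maps. Put
$$\dim K=\dim_{P,Q}K=\dim_{\bar{\mathcal A}}K_c .$$
This is monotone and subadditive. A bimodule generated by one vector has dimension $\le1$, and $\le(\tau\otimes\tau)(e)$ if that vector is fixed by a projection $e\in\mathcal A$. For nonzero projections $p\in P$ and $q\in Q$ we have $(pKq)_c=pK_cq$. With normalized traces on the corners, the usual compression formula gives
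$$\tau(p)\tau(q)\dim_{pPp,\,qQq}(pKq)\le\dim_{P,Q}K,\tag{1}$$
with equality if $p$ and $q$ have central support $1$.

*Known results.* We use the following, all of which are collected in [11, §§2–3].

**(A)** If $P$ is amenable, then $h(P:M)\le0$. If $N\subseteq N_1\subseteq M_1\subseteq M$, then $h(N:M)\le h(N_1:M_1)$.

**(B)** ([9, Theorem 3.8]) Let $P$ be diffuse and regard $L^2(M)$ as a $P$–$P$ bimodule. The von Neumann algebra $P_1$ generated by the affiliated operators in $L^2(M)\ominus L^2(M)_c$ satisfies $h(P_1:M)=h(P:M)$.

**(C)** ([10], [2], [3], [11]) If $1<r\le\infty$ and $N\subseteq L(F_r)$ is nonamenable, then $h(N:L(F_r))>0$, and hence $h(N)>0$.

**Lemma 1.1.** *Let $\xi=(\xi_i)_{i\in I}$ be a finite family in a bimodule $K$ with $\dim K\le D<\infty$, and let $\alpha>0$. There is a self-adjoint $b\in M_I(\mathcal A)$ such that $\|b\xi-\xi\|_2<\alpha$ and $(\operatorname{Tr}\otimes\tau\otimes\tau)(b^2)<D+1$.*

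*Proof.* The von Neumann algebra generated by $M_I(\mathcal A)$ on $(K\oplus L^2(\bar{\mathcal A}))^I$ is the direct sum of $M_I(\bar{\mathcal A})$, acting on the coarse part, and an algebra acting on its complement. Let $\xi'$ be the coarse component of $\xi$. Its vector functional on $M_I(\bar{\mathcal A})$ has a density $\rho$, with support $e$.

For rows $x\in\bar{\mathcal A}^I$, the map $\sum x_i\xi_i'\mapsto x\rho^{1/2}$ is a multiple of an isometry. So the module generated by the $\xi_i'$ is isomorphic to $L^2(\bar{\mathcal A})^Ie$, and $(\operatorname{Tr}\otimes\tau\otimes\tau)(e)\le D$.

The projection $e\oplus1$ fixes $\xi$. Approximate it strongly by self-adjoint elements $b\in M_I(\mathcal A)$. The trace of $b^2$ is a finite sum of terms $\|b\eta\|^2$ with fixed $\eta\in L^2(\bar{\mathcal A})^I$, so both inequalities eventually hold. ∎

The next lemma is a form of the Elias argument for spherical codes.

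**Lemma 1.2.** *Let $V$ be a finite dimensional subspace of a complex Hilbert space, and let $a,b>0$ with $4b\le a^2$. Suppose that $y_1,\dots,y_R$ satisfy $\|y_i\|\le1$, $\|\Pi_Vy_i\|\ge a$, and $|\langle y_i,y_j\rangle|\le b$ for $i\ne j$. Then*
$$R\le b^{-1}\exp(4ba^{-2}\dim V).$$

*Proof.* Put $\rho=2b/a^2\le1/2$, and let $z$ be uniformly distributed on the unit sphere of $V$. For a unit vector $x\in V$, the event $|\langle x,z\rangle|^2\ge\rho$ has probability $(1-\rho)^{\dim V-1}\ge e^{-2\rho\dim V}$. Hence some $z$ has $|\langle y_i,z\rangle|^2\ge2b$ for $R'\ge Re^{-2\rho\dim V}$ indices $i$. Multiply these $y_i$ by phases to make $\langle y_i,z\rangle$ positive, and let $y$ be their sum. Then $2bR'^2\le\|y\|^2\le R'+bR'^2$, so $R'\le1/b$. ∎

## §2. Irreducible tuples and linear subspaces.

**Definition 2.1.** Let $0<\delta<1/2$ and $0<\gamma\le1$. A tuple $\sigma\in U(m)^s$ is *$(\delta,\gamma)$-irreducible* if $\mathcal E_\sigma(f)\ge\gamma$ for every projection $f\in M_m$ with $\delta\le\operatorname{tr}f\le1-\delta$.

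This says nothing about small projections, so it does not give a spectral gap. The next two lemmas recover a gap by adding a small potential.

**Lemma 2.2.** *If $\sigma$ is $(\delta,\gamma)$-irreducible, there is $W\ge0$ in $M_m$ with $\|W\|_2\le7\delta^{1/2}$ such that, for all self-adjoint $a\in M_m$,*
$$\|a-\operatorname{tr}a\|_2^2\le\gamma^{-2}\mathcal E_\sigma(a)+\operatorname{tr}(Wa^2).\tag{2}$$

*Proof.* We begin with Connes' joint distribution trick [4]. Let $f_t=1_{(t,\infty)}(a)$. For a unitary $v$, let $\nu$ be the probability measure on $\mathbf R^2$ with $\nu(I\times J)=\operatorname{tr}(1_I(a)\,v1_J(a)v^*)$. Then
$$\int\|f_t-vf_tv^*\|_2^2\,dt=\int|x-y|\,d\nu\le\|a-vav^*\|_2 .$$
Averaging over the entries of $\sigma$ gives $\int\mathcal E_\sigma(f_t)\,dt\le\mathcal E_\sigma(a)^{1/2}$.

Let $\mu$ be the distribution of $a$, and let $t_-\le t_+$ be its $\delta$- and $(1-\delta)$-quantiles. Irreducibility applies to $f_t$ for $t_-<t<t_+$, so $t_+-t_-\le\gamma^{-1}\mathcal E_\sigma(a)^{1/2}$. Now
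$$\|a-\operatorname{tr}a\|_2^2=\tfrac12\iint(x-y)^2\,d\mu(x)\,d\mu(y),$$
and the complement of $[t_-,t_+]^2$ has measure at most $4\delta$. Using the Cauchy–Schwarz inequality on that complement, we get
$$q(a):=\|a-\operatorname{tr}a\|_2^2-\gamma^{-2}\mathcal E_\sigma(a)\le4\delta^{1/2}\|a\|_4^2 .$$

Let $a_1,\dots,a_l$ be self-adjoint and put $X=\sum\pm a_i$, with independent random signs. Since $\operatorname{tr}(a_ia_ja_ia_j)\le\operatorname{tr}(a_i^2a_j^2)$, we have $\mathbf E\|X\|_4^4\le3\|\sum a_i^2\|_2^2$. As $q$ is a quadratic form,
$$\sum q(a_i)=\mathbf E\,q(X)\le7\delta^{1/2}\Bigl\|\sum a_i^2\Bigr\|_2 .$$
Thus the convex cone of all pairs $(\sum a_i^2,\sum q(a_i))$ is disjoint from the open convex cone $\{(x,t)\mid t>7\delta^{1/2}\|x\|_2\}$ in $M_m^{sa}\times\mathbf R$. Choose a linear functional that is nonpositive on the first cone and positive on the second. It is positive at $(0,1)$, so we may take it to be $t-\operatorname{tr}(W_0x)$ with $W_0$ self-adjoint. Then $\|W_0\|_2\le7\delta^{1/2}$ and $q(a)\le\operatorname{tr}(W_0a^2)$. Let $W$ be the positive part of $W_0$. ∎

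**Lemma 2.3.** *Let $\sigma$ and $W$ be as in Lemma 2.2, and let $\sigma'\in U(m)^s$ satisfy $d(\sigma,\sigma')\ge\varepsilon$. Then for all $\xi\in M_m$,*
$$\gamma^{-2}\mathcal E_{\sigma,\sigma'}(\xi)+\operatorname{tr}(W\xi\xi^*)\ge\frac{\varepsilon^2}{36}\|\xi\|_2^2 .$$

*Proof.* Assume $\|\xi\|_2=1$ and call the left side $t$. Write $\xi=av$ with $a=(\xi\xi^*)^{1/2}$ and $v$ unitary. The Araki–Yamagami inequality [1] states that $\||x|-|y|\|_2^2\le2\|x-y\|_2^2$. Applied to $x=(\sigma_i\xi\sigma_i'^*)^*$ and $y=\xi^*$, it gives $\mathcal E_\sigma(a)\le2\mathcal E_{\sigma,\sigma'}(\xi)$. By (2), $1-(\operatorname{tr}a)^2\le2t$. Since $0\le\operatorname{tr}a\le1$, it follows that $\|\xi-v\|_2^2=2(1-\operatorname{tr}a)\le4t$. Therefore
$$\varepsilon/2\le\mathcal E_{\sigma,\sigma'}(v)^{1/2}\le\mathcal E_{\sigma,\sigma'}(\xi)^{1/2}+\|\xi-v\|_2\le3t^{1/2}.\qquad∎$$

**Proposition 2.4.** *For $\varepsilon,\rho\in(0,1)$ there is $\delta\in(0,1/2)$ with the following property. Let $0<\gamma\le1$, put $\kappa=\gamma^2\varepsilon^2/160$, and let $n$ be sufficiently large in terms of $\varepsilon,\rho,\gamma$. Let $m\le k$ and let $V$ be a linear subspace of $(M_k)^{S^n}$. Let $\Sigma\subset U(m)^s$ be a set of $(\delta,\gamma)$-irreducible tuples at mutual $d$-distance $\ge\varepsilon$. Suppose that for each $\sigma\in\Sigma$ there are isometries $A,B:\mathbf C^m\to\mathbf C^k$ with*
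$$\|\Pi_V(A\sigma^{(n)}B^*)\|_2\ge\rho.\tag{3}$$
*Then $|\Sigma|\le e^{4\kappa n}\exp(4e^{-2\kappa n}\dim V)$.*

*Proof.* Choose $\delta$ so that
$$14\delta^{1/2}\rho^{-1}\log(2/\rho)<\varepsilon^2/160.\tag{4}$$
For $\sigma\in\Sigma$, take $W$ from Lemma 2.2 and put $H=\frac12\log(1+\gamma^2W)$. For $\operatorname{Re}z\ge0$ and $w=(g_1,\dots,g_n)$, define the contraction
$$Y_w(z)=\bigl(e^{-zH}\sigma(g_1)e^{-zH}\bigr)\cdots\bigl(e^{-zH}\sigma(g_n)e^{-zH}\bigr),$$
and let $y(z)=(AY_w(z)B^*)_{w\in S^n}$. Thus $\|y(z)\|_2\le1$.

**Claim 2.4a.** *There is $z$ with $\operatorname{Re}z=1$ and $\|\Pi_Vy(z)\|_2\ge e^{-\kappa n}$.*

By (3) there is a unit vector $\zeta\in V$ such that $\phi(z)=\langle y(z),\zeta\rangle$ has $|\phi(0)|\ge\rho$. The function $\phi$ is holomorphic and bounded by $1$ on $\operatorname{Re}z\ge0$. For real $z\ge0$, telescoping gives
$$\|y(z)-y(0)\|_2\le2nz\|H\|_2\le7nz\gamma^2\delta^{1/2}.$$
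Hence $|\phi(z_0)|\ge\rho/2$ at $z_0=\rho/(14n\gamma^2\delta^{1/2})$, and $z_0<1$ for large $n$. By the three lines theorem and (4),
$$\sup_{\operatorname{Re}z=1}|\phi(z)|\ge(\rho/2)^{1/z_0}>e^{-\kappa n}.$$
This proves the claim. Fix such a $z$ for each $\sigma$, and put $y_\sigma=y(z)$.

**Claim 2.4b.** *For distinct $\sigma,\sigma'\in\Sigma$ we have $|\langle y_\sigma,y_{\sigma'}\rangle|\le e^{-4\kappa n}$.*

Mark with primes the objects attached to $\sigma'$. On $M_m$, put
$$T=T_{\sigma,\sigma'},\qquad L\xi=e^{-H}\xi e^{-H'},\qquad \tilde L\xi=e^{-zH}\xi e^{-\bar z'H'} .$$
Then $\mathbf E_wY_w(z)\xi Y'_w(z')^*=(\tilde LT\tilde L)^n\xi$, so
$$\langle y_\sigma,y_{\sigma'}\rangle=\frac mk\operatorname{tr}\bigl(A'^*A\cdot(\tilde LT\tilde L)^n(B^*B')\bigr).$$
Now $\tilde L$ is the product of $L$ and a unitary commuting with $L$, while $A'^*A$ and $B^*B'$ are contractions. Hence $|\langle y_\sigma,y_{\sigma'}\rangle|\le\|LTL\|^n$.

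Since $T\ge0$, the norm $\|LTL\|$ is the supremum of $\langle T\xi,\xi\rangle/\|L^{-1}\xi\|_2^2$ over unit vectors $\xi$. For such $\xi$,
$$\|L^{-1}\xi\|_2^2\ge\|e^H\xi\|_2^2=1+\gamma^2\operatorname{tr}(W\xi\xi^*).$$
So by Lemma 2.3 the ratio is at most
$$\frac{1-\mathcal E_{\sigma,\sigma'}(\xi)}{1+\gamma^2\operatorname{tr}(W\xi\xi^*)}
\le\frac1{1+\mathcal E_{\sigma,\sigma'}(\xi)+\gamma^2\operatorname{tr}(W\xi\xi^*)}
\le\frac1{1+\gamma^2\varepsilon^2/36}\le e^{-4\kappa}.$$
This proves the second claim. The proposition now follows from Lemma 1.2, with $a=e^{-\kappa n}$ and $b=e^{-4\kappa n}$. ∎

An arbitrary tuple can be cut into irreducible blocks and small blocks by the pigeonhole argument familiar from regularity lemmas.

**Lemma 2.5.** *Let $0<\delta<1/2$, $0<\theta<1$ and $J=\lceil1/(\delta\theta)\rceil$. Let $\lambda_0,\dots,\lambda_J\in(0,1]$ satisfy $\lambda_{j+1}\le\lambda_j/2$. For every $U\in U(k)^s$ there are $j<J$ and $\tilde U\in U(k)^s$ such that:*

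1. *$\|U-\tilde U\|_2\le\lambda_{j+1}$;*
2. *$\tilde U$ is a direct sum of at most $J$ blocks, for some orthogonal decomposition of $\mathbf C^k$;*
3. *every block of size $\ge\theta k$ is $(\delta,\lambda_j^2/64)$-irreducible.*

*Proof.* Let $R_j$ be the largest number of blocks in a unitary tuple within $\lambda_j$ of $U$, all of whose blocks have size $\ge\delta\theta k$. Then $J\ge R_0\ge\dots\ge R_J\ge1$, so $R_j=R_{j+1}$ for some $j$. Let $\tilde U$ realize $R_{j+1}$.

Suppose that a block $\sigma$ of size $\ge\theta k$ has a projection $f$ with $\delta\le\operatorname{tr}f\le1-\delta$ and $\mathcal E_\sigma(f)<\lambda_j^2/64$. Then $\sigma^0=f\sigma f+(1-f)\sigma(1-f)$ is within $\lambda_j/4$ of $\sigma$. A unitary in the polar decomposition of a matrix is a nearest unitary to it in $\|\cdot\|_2$. So $\sigma^0$ is within $\lambda_j/4$ of a unitary tuple commuting with $f$. Substituting this tuple for $\sigma$ gives $R_{j+1}+1$ blocks of size $\ge\delta\theta k$, within $\lambda_{j+1}+\lambda_j/2\le\lambda_j$ of $U$. This contradicts $R_j=R_{j+1}$. ∎

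## §3. Growth of bimodules and 1-bounded entropy.

For $0\le t<\infty$, call a pair $(P,Q)$ of subalgebras of $M$ *$t$-small* if $h(P:M)+h(Q:M)\le t$, or if $P=Q$ and $h(P:M)\le t$. By (A), every pair of amenable subalgebras is $0$-small.

**Lemma 3.1.** *Let $(P,Q)$ be $t$-small, and let $K\subseteq L^2(M)$ be a $P$–$Q$ subbimodule with $\dim K\le D<\infty$. Let $\xi\in K^I$ be a finite family and let $\alpha,\eta>0$. There are $\zeta\in M^I$ with $\|\zeta-\xi\|_2<\alpha$, and $\mathcal O$, such that the following holds for large $k$.*

*There is a collection of at most $e^{(t+\eta)k^2}$ subspaces $V\subseteq(M_k)^I$, each of dimension $\le4(D+1)k^2$, such that every $\pi\in\Gamma_k(\mathcal O)$ satisfies*
$$\operatorname{dist}(A\pi(\zeta)B^*,V)\le\alpha\tag{5}$$
*for some $V$ in the collection and some $A,B\in U(k)$.*

*Proof.* Take $b$ from Lemma 1.1 with $\|b\xi-\xi\|_2<\alpha/4$. Then take $\zeta\in M^I$ within $\alpha$ of $\xi$, so close that $\|b\zeta-\zeta\|_2<\alpha/4$. Write $b=\sum_l\Lambda_l\otimes p_l\otimes q_l^{op}$, with self-adjoint $\Lambda_l\in M_I(\mathbf C)$, $p_l\in P$ and $q_l\in Q$.

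Replacing $p_l$ and $q_l^{op}$ by left multiplication by $\pi(p_l)$ and right multiplication by $\pi(q_l)$ defines a self-adjoint operator $\pi(b)$ on $(M_k)^I$. We have
$$\operatorname{Tr}\pi(b)^2=k^2\sum_{l,l'}\operatorname{Tr}(\Lambda_l\Lambda_{l'})\operatorname{tr}(\pi(p_l)\pi(p_{l'}))\operatorname{tr}(\pi(q_l)\pi(q_{l'})).$$
So accurate microstates satisfy $\operatorname{Tr}\pi(b)^2\le(D+1)k^2$ and $\|\pi(b)\pi(\zeta)-\pi(\zeta)\|_2<\alpha/4$.

Let $\varepsilon'>0$. Since $(P,Q)$ is $t$-small, for a suitable $\mathcal O$ and large $k$ we can split $\Gamma_k(\mathcal O)$ into at most $e^{(t+\eta)k^2}$ classes, on each of which both $(\pi(p_l))_l$ and $(\pi(q_l))_l$ range over sets of $d$-diameter $\le\varepsilon'$. (When $P=Q$, cover the combined tuple at a smaller scale.) In each class fix $\pi_0$, and let $V$ be the spectral subspace of $\pi_0(b)$ for $[1/2,\infty)$. Its dimension is at most $4(D+1)k^2$.

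For $\pi$ in the class, choose unitaries $A$ and $B$ that conjugate $(\pi(p_l))_l$ and $(\pi(q_l))_l$, respectively, to within $\varepsilon'$ of the corresponding tuples for $\pi_0$. Then $Z=A\pi(\zeta)B^*$ satisfies
$$\|\pi_0(b)Z-Z\|_2\le\alpha/4+C\varepsilon',$$
where $C$ depends only on $\zeta$ and the expression for $b$. Take $\varepsilon'$ with $C\varepsilon'\le\alpha/4$. Then $\operatorname{dist}(Z,V)\le2\|Z-\pi_0(b)Z\|_2\le\alpha$. ∎

**Theorem 3.2.** *Let $u$ be an $s$-tuple of unitaries in $M$, let $N=W^*(u)$, and let $0\le t<h(N:M)$.*

*(a) There are $c>0$ and $n_0$ such that, whenever $n\ge n_0$, $(P,Q)$ is $t$-small and $K\subseteq L^2(M)$ is a $P$–$Q$ subbimodule,*
$$\|u^{(n)}-\Pi_Ku^{(n)}\|_2\le c\quad\Longrightarrow\quad\dim_{P,Q}K\ge e^{cn}.$$

*(b) If $N'\cap M=\mathbf C$, then for each $0<\beta\le1$ there are $c>0$ and $n_0$ for which the same conclusion follows from $\|\Pi_Ku^{(n)}\|_2^2\ge\beta$.*

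*Proof.* In case (a), put $\beta=1$. Choose $\varepsilon,\eta,\theta\in(0,1)$ with
$$h_\varepsilon(u:M)>t+3\eta,\qquad 2s\theta\log(9/\varepsilon)\le\eta,\tag{6}$$
and put $\alpha=\beta\theta/16$. Given $n$, a $t$-small pair $(P,Q)$ and a subbimodule $K$, let
$$\xi=\Pi_Ku^{(n)},\qquad x=\mathbf E_w\,u(w)\xi_w^*\in L^2(M).$$
Call $(n,P,Q,K)$ *admissible* if
$$\|E_{N'\cap M}(x)-\beta'\|_2\le4\alpha\quad\text{for some real }\beta'\ge\beta.\tag{7}$$
In case (a) this holds as soon as $c\le4\alpha$, because $\|x-1\|_2\le\|u^{(n)}-\xi\|_2$. In case (b) it holds because $E_{N'\cap M}(x)=\tau(x)=\|\xi\|_2^2$.

Suppose the theorem fails. Then for every $\kappa>0$ there are admissible quadruples with $n$ arbitrarily large and $\dim K\le e^{\kappa n}$.

Let $\delta$ be given by Proposition 2.4 for the separation $\varepsilon/4$ and $\rho=4\alpha$. Put $J=\lceil1/(\delta\theta)\rceil$ and $\lambda_0=\varepsilon/4$. For $j=0,\dots,J-1$ we make the following choices, in order.

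1. Put $\gamma_j=\lambda_j^2/64$, and let $\kappa_j$ be the corresponding constant of Proposition 2.4.

2. Choose an admissible $(n_j,P_j,Q_j,K_j)$ with $\dim K_j\le e^{\kappa_jn_j}$. Here $n_j$ is to be large enough for Proposition 2.4, and such that $32e^{-\kappa_jn_j}\le\eta\theta$. Let $\beta_j$ be the number in (7).

3. Apply Lemma 3.1 to $\Pi_{K_j}u^{(n_j)}$, obtaining $\zeta^j$ and collections of subspaces of dimension $\le8e^{\kappa_jn_j}k^2$. Put $x_j=\mathbf E_wu(w)(\zeta^j_w)^*\in M$.

4. The powers of $T_u$ converge strongly to the projection onto $L^2(N'\cap M)$. So we can choose $l_j$ with $\|T_u^{l_j}x_j-\beta_j\|_2<5\alpha$.

5. Choose $0<\lambda_{j+1}\le\lambda_j/2$ with $(n_j+2l_j)s^{1/2}\lambda_{j+1}\max_w\|\zeta_w^j\|\le\alpha$.

For a microstate $\pi$ and $U\in U(k)^s$, write $X_j(U)=\mathbf E_wU(w)\pi(\zeta^j_w)^*$. Fix $\mathcal O$ so fine that, for all $j<J$, the conclusion of Lemma 3.1 holds and every $\pi\in\Gamma_k(\mathcal O)$ satisfies
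$$\|\pi(\zeta^j)\|_2\le2,\qquad\|T_{\pi(u)}^{l_j}X_j(\pi(u))-\beta_j\|_2<5\alpha.\tag{8}$$

Let $k$ be large and $\pi\in\Gamma_k(\mathcal O)$. Lemma 2.5, applied to $\pi(u)$, gives an index $j$ and a block tuple $\tilde U$. Lemma 3.1, for this $j$, gives $V$, $A$ and $B$. Call $(j,V)$ the *type* of $\pi$. There are at most $Je^{(t+\eta)k^2}$ types.

**Claim 3.2a.** *Every block $\sigma$ of $\tilde U$ of size $m\ge\theta k$ satisfies (3), for suitable isometries, with $n=n_j$ and $\rho=4\alpha$.*

Let $\iota:\mathbf C^m\to\mathbf C^k$ be the inclusion of the block and let $e=\iota\iota^*$. Put
$$y=A\iota\,\sigma^{(n_j)}(B\iota)^*=Ae\tilde U^{(n_j)}B^*,\qquad Z=A\pi(\zeta^j)B^*.$$
Since $e$ commutes with $\tilde U$,
$$\langle y,Z\rangle=\operatorname{tr}\bigl(eX_j(\tilde U)\bigr)=\operatorname{tr}\bigl(e\,T_{\tilde U}^{l_j}X_j(\tilde U)\bigr).$$
Each term of the average $T_{\tilde U}^{l_j}X_j(\tilde U)$ involves $n_j+2l_j$ letters of $\tilde U$. Each of these is within $s^{1/2}\lambda_{j+1}$ of the corresponding letter of $\pi(u)$. By (8) and the choice of $\lambda_{j+1}$, it follows that $\|T_{\tilde U}^{l_j}X_j(\tilde U)-\beta_j\|_2\le6\alpha$. Hence
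$$|\langle y,Z\rangle|\ge\beta\theta-6\alpha=10\alpha .$$
By (5), $|\langle y,\Pi_VZ\rangle|\ge9\alpha$. As $\|Z\|_2\le2$, we get $\|\Pi_Vy\|_2\ge4\alpha$, which proves the claim.

Now fix a type $(j,V)$. For each $m\ge\theta k$, take a maximal $\varepsilon/4$-separated set among the blocks of size $m$ that arise from microstates of this type. These blocks are $(\delta,\gamma_j)$-irreducible. By the claim and Proposition 2.4, the set has at most $Ce^{\eta\theta k^2}$ elements, where $C=\max_je^{4\kappa_jn_j}$ does not depend on $k$. Each $\tilde U$ has at most $1/\theta$ blocks of size $\ge\theta k$.

For $m<\theta k$, the set $U(m)^s$ lies in a Euclidean unit ball of real dimension $2sm^2$. It therefore has an $\varepsilon/4$-net with at most $(9/\varepsilon)^{2sm^2}$ elements. The sizes of the small blocks of $\tilde U$ satisfy $\sum m^2\le\theta k^2$. So by (6), once the sizes are fixed, there are at most $e^{\eta k^2}$ choices of net points for all the small blocks together.

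There are at most $(k+1)^J$ lists of block sizes. Replacing each block of $\tilde U$ by a nearby element of the appropriate set gives a tuple at $d$-distance $\le\varepsilon/4$ from $\tilde U$, and hence $\le\varepsilon/2$ from $\pi(u)$. Thus
$$\operatorname{cov}_\varepsilon\{\pi(u)\mid\pi\in\Gamma_k(\mathcal O)\}\le Je^{(t+\eta)k^2}(k+1)^J\,C^{1/\theta}e^{2\eta k^2}.$$
Letting $k\to\infty$ gives $h_\varepsilon(u:M)\le t+3\eta$, contrary to (6). ∎

**Corollary 3.3.** *Let $u$ be a finite tuple of unitaries in $L(F_r)$, where $1<r\le\infty$. Let $D_n$ be the infimum, over amenable $P,Q\subseteq L(F_r)$, of the dimension of the $P$–$Q$ bimodule generated by $u^{(n)}$. If $W^*(u)$ is amenable, then $D_n\le1$ for all $n$. Otherwise there is $c>0$ such that $e^{cn}\le D_n\le(2s+1)^n$ for all large $n$.*

*Proof.* In the first case take $P=W^*(u)$ and $Q=\mathbf C$. In the second, the lower bound follows from (C) and Theorem 3.2, and the upper bound from counting words. ∎

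The assertion about property C in the next corollary is due to Hayes [9]. It is included to show that Theorem 3.2 covers both results of [5].

**Corollary 3.4.** *Let $M$ be a II$_1$-factor with $h(M)>0$, for instance a nonamenable subfactor of $L(F_r)$. Then $M$ is not weakly thin, has no abelian subalgebra of finite multiplicity, and does not have property C.*

*Proof.* Choose a finite tuple $u$ of unitaries with $h(W^*(u):M)>0$, and apply Theorem 3.2(a) with $t=0$. Taking $K=L^2(M)$ gives $\dim_{P,Q}L^2(M)=\infty$ for all amenable $P$ and $Q$. This proves the first two assertions.

Suppose $M$ has property C, in the form stated in [5, 2.1]. Then there are $y_1,\dots,y_m$ whose span contains each entry of $u^{(n_0)}$ to within $c/2$, and which have the following property. For every $\beta>0$ there are mutually commuting abelian algebras $A_j$, with no minimal projections of trace $>\beta$, and elements $y_j'\in A_j'\cap M$ with $\|y_j-y_j'\|_2<\beta$.

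Let $A$ be the abelian algebra generated by the $A_j$, and let $K$ be the $A$–$A$ bimodule generated by the $y_j'$. Take a finite partition of unity $(p_l)$ in $A_j$ with all traces $\le\beta$. The projection $\sum p_l\otimes p_l^{op}$ fixes $y_j'$ and has trace $\le\beta$. Hence $\dim K\le m\beta$. For small $\beta$, this contradicts Theorem 3.2(a). ∎

**Remark 3.5.** Let $G$ be a finitely generated group with amenable subgroups $H_1$ and $H_2$. Each double coset $H_1gH_2$ spans a cyclic $L(H_1)$–$L(H_2)$ bimodule. So if the number of double cosets meeting the ball of radius $n$ is $e^{o(n)}$, even along a subsequence, then $h(L(G))\le0$.

## §4. Infinite multiplicity and 1-bounded entropy.

When $P$ or $Q$ has a center, infinite dimension is weaker than infinite multiplicity: over a masa, the multiplicity function could be finite everywhere without being integrable. We exclude this by using the uniformity of Theorem 3.2 in $P$ and $Q$.

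**Theorem 4.1.** *Let $M$ be a II$_1$-factor with separable predual, and let $P,Q\subseteq M$ be diffuse subalgebras with $h(P:M)+h(Q:M)<h(M)$. Then, as $P$–$Q$ bimodules,*
$$L^2(M)_c\cong\bigl(L^2(P)\otimes L^2(Q)\bigr)^{\oplus\infty}.$$

*Proof.* Put $t=h(P:M)+h(Q:M)$ and $\mathcal H=L^2(M)_c$. If the conclusion fails, the center-valued dimension of $\mathcal H$ is not identically infinite. So there is a nonzero projection $z\in Z(P)\bar\otimes Z(Q)$ with $D:=\dim z\mathcal H<\infty$.

Choose an $s$-tuple $u$ of unitaries with $h(W^*(u):M)>t$, and let $c$ and $n_0$ be as in Theorem 3.2(a). Fix $n\ge n_0$ with $e^{cn}>D+1$, and put $\eta=\frac14(4s)^{-n}$.

Approximating $z$ by finite orthogonal sums of product projections, we find nonzero projections $p_0\in Z(P)$ and $q_0\in Z(Q)$ with
$$(\tau\otimes\tau)\bigl((p_0\otimes q_0)(1-z)\bigr)\le\eta\,\tau(p_0)\tau(q_0).$$
By diffuseness there are integers $a,b$ and projections $p\le p_0$ in $P$ and $q\le q_0$ in $Q$ with
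$$\tau(p)=1/a\ge\tau(p_0)/2,\qquad\tau(q)=1/b\ge\tau(q_0)/2 .$$
Then $(p\otimes q^{op})(1-z)$ has normalized trace $\le4\eta$ in $pPp\,\bar\otimes\,(qQq)^{op}$.

As $M$ is a factor, it contains partial isometries $v_1,\dots,v_a$ and $v_1',\dots,v_b'$ with $v_i^*v_i=p$, $v_j'^*v_j'=q$ and $\sum v_iv_i^*=\sum v_j'v_j'^*=1$. Put
$$\tilde P=\sum_{i,i'}v_iPv_{i'}^*\cong M_a\otimes pPp,\qquad\tilde Q=\sum_{j,j'}v_j'Qv_{j'}'^*\cong M_b\otimes qQq .$$

**Claim 4.1a.** *The pair $(\tilde P,\tilde Q)$ is $t$-small.*

Let $x$ be a finite tuple in $\tilde P$ and let $\varepsilon>0$. Let $y$ be the tuple in $P$ formed by $p$ and the entries of all the $v_i^*xv_{i'}$. Suppose $\pi$ and $\pi'$ are microstates and $A$ is a unitary with $\|A\pi(y)A^*-\pi'(y)\|_2\le\varepsilon'$. Put
$$A'=\sum_i\pi'(v_i)A\pi(v_i)^*,$$
so that $\|A'\|\le a$. Then
$$A'^*A'\approx\sum_i\pi(v_i)A^*\pi'(p)A\pi(v_i)^*\approx1$$
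and
$$A'\pi(x)A'^*\approx\sum_{i,i'}\pi'(v_i)A\pi(v_i^*xv_{i'})A^*\pi'(v_{i'})^*\approx\pi'(x).$$
The errors in $\|\cdot\|_2$ tend to $0$, uniformly in $k$, as $\varepsilon'\to0$ and the accuracy increases. Replace $A'$ by a unitary in its polar decomposition. For small $\varepsilon'$ and accurate microstates we obtain $d(\pi(x),\pi'(x))\le\varepsilon$. Hence $h_\varepsilon(x:M)\le h_{\varepsilon'}(y:M)$, and so $h(\tilde P:M)\le h(P:M)$. The same argument applies to $\tilde Q$, and the claim follows.

Let $K_0\subseteq pL^2(M)q$ be the sum of three mutually orthogonal $pPp$–$qQq$ bimodules:

- $p(L^2(M)\ominus\mathcal H)q$, which has dimension $0$;
- $p(z\mathcal H)q$, which has dimension $\le abD$ by (1);
- the bimodule generated by the components in $(1-z)\mathcal H$ of the vectors $v_i^*u(w)v_j'$, for $w\in S^n$.

The third has $ab(4s)^n$ generators, each contributing dimension $\le4\eta$. So its dimension is at most $ab$, and $\dim K_0\le ab(D+1)$.

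Put $K=\bigoplus_{i,j}v_iK_0v_j'^*$. This is a $\tilde P$–$\tilde Q$ subbimodule of $L^2(M)$ containing every $u(w)$, $w\in S^n$. Apply the case of equality in (1) to the projections $v_1v_1^*\in\tilde P$ and $v_1'v_1'^*\in\tilde Q$. It gives
$$\dim_{\tilde P,\tilde Q}K=(ab)^{-1}\dim K_0\le D+1<e^{cn},$$
which contradicts Theorem 3.2(a). ∎

For a masa $A\subset M$, the Pukánszky invariant $\operatorname{Puk}(A)$ is the set of $m\in\mathbf N\cup\{\infty\}$ such that the commutant of the left and right actions of $A$ on $L^2(M)\ominus L^2(A)$ has a summand of type I$_m$.

**Corollary 4.2.** *If $M$ is a II$_1$-factor with separable predual and $h(M)>0$, then $\infty\in\operatorname{Puk}(A)$ for every masa $A\subset M$. For $r\in\{2,3,\dots,\infty\}$, a subset of $\mathbf N\cup\{\infty\}$ is the Pukánszky invariant of a masa in $L(F_r)$ if and only if it contains $\infty$.*

*Proof.* Since $A$ is diffuse, $L^2(M)_c$ is orthogonal to $L^2(A)$. Its projection is central in the commutant. By Theorem 4.1, the corresponding summand is $A\bar\otimes A\bar\otimes B(\ell^2)$, which has type I$_\infty$. Conversely, [6, Theorem 3.3] realizes every set containing $\infty$ in each $L(F_r)$. ∎

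**Corollary 4.3.** *Let $N$ be a nonamenable subfactor of $L(F_r)$, where $1<r\le\infty$, and let $P$ be a maximal amenable subalgebra of $N$. Then, as $P$–$P$ bimodules,*
$$L^2(N)\ominus L^2(P)\cong\bigl(L^2(P)\otimes L^2(P)\bigr)^{\oplus\infty}.$$

*Proof.* The algebra $P$ is diffuse, since a matrix summand could be enlarged inside $N$. Hence $L^2(P)\subseteq L^2(N)\ominus L^2(N)_c$. We now argue as in [11]. By (A) and (B), the algebra $P_1\supseteq P$ generated by $L^2(N)\ominus L^2(N)_c$ satisfies
$$h(P_1:L(F_r))\le h(P_1:N)=h(P:N)\le0 .$$
By (C) it is amenable, so $P_1=P$. Therefore $L^2(N)_c=L^2(N)\ominus L^2(P)$, and Theorem 4.1 applies because $h(N)>0$. ∎
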